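\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newenvironment{pf}{\begin{trivlist}\item[]\textsc{Proof:}}{\qed\end{trivlist}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Hk}{\mathrm{Hk}}
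\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Eu}{Eu}

\begin{document}

\title[Quantum Cohomology of Moduli of Bundles]{The Quantum Cohomology of the Moduli Space of Bundles in Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the moduli space of stable bundles of any coprime rank and degree on a Riemann surface of genus at least two, we determine the small quantum cohomology ring, which was previously known in rank two. We construct a quantum Kirwan map from the cohomology of the stack of all coherent sheaves. We show that it is onto, and that its kernel is given by the $q$-commutators in the cohomological Hall algebra of the curve. From this we derive explicit deformations of Mumford's relations, and prove that they are complete in every rank once $q$ is inverted. Finally we identify the points of the spectrum with the solutions of a polynomial Pell equation, from which the eigenvalues of quantum multiplication by the first Chern class can be read off.
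\end{abstract}
\maketitle

\section*{Introduction}

No example has done more to shape the theory of Hamiltonian group actions than the moduli space of stable bundles on a Riemann surface. Atiyah and Bott \cite{AB83} obtained it as a symplectic quotient of the space of connections, and found generators for its cohomology by stratifying that space with the Yang--Mills functional. The relations among these generators come from the unstable strata. Mumford wrote down a family of them, which Kirwan \cite{Kir92} proved complete in rank two. In higher rank Mumford's family is not enough \cite{Ear97}, and a complete one was found by Earl and Kirwan \cite{EK04}. Witten \cite{Wit92} predicted the intersection numbers by nonabelian localization, and Jeffrey and Kirwan \cite{JK98} proved his formulas. As Sawin \cite{Saw05} points out, the general theorems that grew out of this example concern finite-dimensional spaces, and so do not apply to the example itself.

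The same thing has happened in quantum cohomology. For finite-dimensional quotients there is now a general theory, including Woodward's quantum Kirwan map \cite{Woo15} and the shift operator methods of Iritani \cite{Iri23} and of Pomerleano and Teleman \cite{PT24}. For the moduli space of bundles, Donaldson \cite{Don95} treated rank two and genus two. Following predictions of Bershadsky, Johansen, Sadov and Vafa \cite{BJSV95}, Mu\~noz \cite{Mun99} determined the ring in rank two and every genus. The parallel ring in rank three instanton Floer homology was studied by Daemi and Xie \cite{DX20} and by Daemi, Iida and Scaduto \cite{DIS24}, who found part of its spectrum. To our knowledge the quantum cohomology ring has not been determined in any rank greater than two.

In this paper we determine it in all ranks. We work on the stack of all coherent sheaves on the surface $\Sigma$. This is the algebraic form of the space of connections modulo gauge transformations, with every unstable stratum retained and with torsion allowed. Classically, a class on this stack vanishes on the moduli space if it is supported on sheaves with a destabilizing subsheaf. We show that in quantum cohomology such a class is instead equal to a power of $q$ times the class obtained by exchanging the subsheaf and the quotient, and that these relations are complete (Theorem \ref{th:kernel}). The reason is that an elementary modification of a sheaf on $\PP^1\times\Sigma$ along a fiber performs exactly this exchange. Together with Witten's formulas, the relations also determine the Poincar\'e pairing.

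The relations can be made entirely explicit (Theorem \ref{th:mumford}), and then they can be solved. Let $N$ be the moduli space of rank $r$ and fixed determinant of degree $d$, with $0<d<r$ coprime, in genus $g$. Theorem \ref{th:spectrum} says that the points of the spectrum of $QH^*(N)$ at $q=1$ are the solutions in monic polynomials $P,A,C$ of
\[
DA^2-C^2=4(-1)^{r(g-1)+d}D^g,\qquad D=P^2-4(-1)^r,
\]
where $P$ has degree $r$ and no $x^{r-1}$ term, and $A$ has degree $r(g-1)+d$. The eigenvalue of $c_1(N)$ is $2r$ times the second coefficient of $A$. The curve $y^2=D(x)$ is the Seiberg--Witten curve of $SU(r)$ gauge theory. The solutions for which it is rational include the eigenvalue $4r(g-1)\cot(\pi/2r)$ and, when $r=2$, the eigenvalues of Mu\~noz. Already in rank three there are further solutions, on curves of positive genus. We do not compute the multiplicities of the eigenvalues.

Several of our tools come from elsewhere. Quasimaps are due to Ciocan-Fontanine, Kim and Maulik \cite{CKM14}. Their comparison with stable maps is due to Ciocan-Fontanine and Kim \cite{CK14} and Zhou \cite{Zho22}, and for moduli of sheaves on surfaces to Nesterov \cite{Nes21}. We give a direct proof of the version we need, using a variant of the twisted graph spaces of Clader, Janda and Ruan \cite{CJR17} and Wang \cite{Wan19}. The Hall product is that of \cite{KS11,SS20}. Its use to describe the classical kernel parallels \cite{EK04} and, for quivers, \cite{FR18}. Our elementary modifications play the role of the shift operators of \cite{Iri23,PT24}, and the first of our explicit relations is a form of Nekrasov's $qq$-character \cite{Nek16}.

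The paper has five sections. Section 1 describes the stack of sheaves, its Hall algebra and the classical Kirwan map. Section 2 introduces quasimaps and proves the identity coming from elementary modifications. Section 3 compares quasimaps with stable maps, constructs the quantum Kirwan map and finds its kernel. Section 4 reduces the kernel to explicit relations, and Section 5 solves them.

\section{The Stack of Sheaves}

Throughout, $\Sigma$ is a smooth complex projective curve of genus $g\ge2$ with a base point $p$, and $v=(r,d)$ is a pair of coprime integers with $0<d<r$. (Tensoring with a line bundle brings any $d$ prime to $r\geq 2$ into this range.) Let $M$ be the moduli space of stable bundles of rank $r$ and degree $d$, and let $N\subset M$ be a fiber of the determinant map.

Cohomology has complex coefficients, and \emph{the degree of a class is half its cohomological degree}. We write $\pt\in H^2(\Sigma)$ for the class of a point. The symbol $\RHom$ denotes the derived Hom along $\Sigma$, which for families is a perfect complex on the base. For a perfect complex $V$ of rank $\rho$ put $c_x(V)=\sum_i c_i(V)x^{\rho-i}$. We write $\Res$ for the coefficient of $x^{-1}$.

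The manifold $N$ is Fano of index two, and every rational curve in $M$ lies in a fiber of the determinant map. Such a curve has degree $\beta$ if $c_1(M)$ takes the value $2\beta$ on it. The small quantum cohomology $QH^*(M)$ is $H^*(M)[q]$ with the product $\star$ in which these curves are weighted by $q^\beta$, so that $\deg q=2$. Restriction to a fiber respects the quantum product. Since $H^*(M)$ is the tensor product of $H^*(N)$ with the exterior algebra on $H^1(M)$ \cite{AB83}, we get
\begin{equation}\label{eq:MN}
QH^*(N)=QH^*(M)/(H^1(M)).
\end{equation}
It is therefore enough to study $M$.

\subsection{The Hall Algebra}
Let $\fC_w$ be the stack of coherent sheaves on $\Sigma$ whose rank and degree are given by the pair $w$. It is smooth and connected. Put $\cH_w=H^*(\fC_w)$, and let $E$ denote the universal sheaf. When $w$ has positive rank, $\cH_w$ is the free supercommutative algebra on the K\"unneth components of $\ch(E)$ of positive degree \cite{Hei12}. For $w_i=(r_i,d_i)$ put
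\[
\langle w_1,w_2\rangle=r_2d_1-r_1d_2,\qquad \chi(w_1,w_2)=-\langle w_1,w_2\rangle-r_1r_2(g-1).
\]

Let $\fF_{w_1,w_2}$ be the stack of exact sequences $0\to F_1\to E\to F_2\to0$ with $F_i$ in $\fC_{w_i}$. It is a vector bundle stack over $\fC_{w_1}\times\fC_{w_2}$, so it is smooth and irreducible, with cohomology $\cH_{w_1}\otimes\cH_{w_2}$. Its projection $\pi$ to $\fC_{w_1+w_2}$ is a relative Quot scheme, with relative tangent complex $\RHom(F_1,F_2)$ of rank $\chi(w_1,w_2)$. The \emph{Hall product}
\[
\gamma_1*\gamma_2=\pi_*(\gamma_1\otimes\gamma_2)
\]
is associative and lowers degree by $\chi(w_1,w_2)$. For $\langle w_1,w_2\rangle>0$ define the \emph{$q$-commutator}
\begin{equation}\label{eq:commutator}
[\gamma_1,\gamma_2]_q=\gamma_1*\gamma_2\mp q^{\langle w_1,w_2\rangle}\gamma_2*\gamma_1,
\end{equation}
where the sign is $+$ exactly when both classes are odd. It is homogeneous. Direct sum of sheaves makes $\cH_{w_1}\otimes\cH_{w_2}$ a module over the cup product ring $\cH_{w_1+w_2}$. By the projection formula, both the product and the commutator are linear over this ring. Whenever we speak of ideals or algebra homomorphisms of $\cH_w$ we mean the cup product.

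\begin{lemma}\label{lm:classical}
If $w$ has positive rank, the classes in $\cH_w$ which vanish on the semistable locus form the sum of the spaces $\cH_{w_1}*\cH_{w_2}$ with $w_1+w_2=w$ and $\langle w_1,w_2\rangle>0$.
\end{lemma}

\begin{pf}
These products are supported on the unstable locus. For the converse, stratify $\fC_w$ by Harder--Narasimhan type, giving torsion the slope $+\infty$. The stratum of type $(w_1,\dots,w_k)$ is smooth of codimension $-\sum_{i<j}\chi(w_i,w_j)$, and only finitely many strata have codimension below a given bound. The space $\bigotimes\cH_{w_i}$ maps onto the cohomology of this stratum, by \cite{AB83} and because the generators found there extend to the stack of all sheaves. List the strata as $S_0,S_1,\dots$, so that each comes after all those with a lower polygon. Then $U_j=S_0\cup\dots\cup S_j$ is open.

Suppose $\alpha$ vanishes on $U_{j-1}$. On $U_j$ it is then the Gysin image of the restriction to $S_j$ of some $\gamma\in\bigotimes\cH_{w_i}$. A sheaf with a filtration of type $(w_i)$ has its polygon on or above that of $S_j$, with equality only when the filtration is the Harder--Narasimhan filtration. So over $U_j$ the stack of such filtrations is $S_j$, and the iterated Hall product of $\gamma$ agrees with $\alpha$ on $U_j$. This product lies in $\cH_{w_1}*\cH_{w-w_1}$. Subtract it and continue. After finitely many steps the codimension of the remaining strata exceeds $\deg\alpha$, and what is left of $\alpha$ is zero.
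\end{pf}

\subsection{The Kirwan Map}
Since $r$ and $d$ are coprime, there is a $K$-theory class $W_1$ on $\Sigma$ with $\chi(E\otimes W_1)=1$ for $E$ in $\fC_v$. Scalars act with weight one on the line bundle $\Lambda=\det R\Gamma(E\otimes W_1)$. Let $\fX$ be the stack of sheaves in $\fC_v$ together with a trivialization of $\Lambda$. Then $\fC_v\cong\fX\times B\Gm$, and $M$ is an open substack of $\fX$ whose complement has codimension at least two. We have $H^*(\fX)=\cH_v/(\upsilon)$, where $\upsilon=c_1(\Lambda)$. Restriction gives the \emph{Kirwan map}
\[
\kappa\colon\cH_v\to H^*(M).
\]
It is onto by \cite{AB83}. Its kernel is generated by $\upsilon$ and the products in Lemma \ref{lm:classical}.

We also need equations for the unstable locus. Let $W$ be a vector bundle with $\chi(E\otimes W)=0$. The line bundle $\det R\Gamma(E\otimes W)^{-1}$ on $\fX$ depends only on the rank and determinant of $W$, and is ample on $M$. It has a canonical section, which vanishes where $H^0(E\otimes W)\ne0$. If the rank is large, the common zero locus of these sections, as $W$ varies, is $\fX\setminus M$ \cite{Fal93,Pop01}.

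Let $L$ be a power of this line bundle which is very ample on $M$, and let $s=(s_0,\dots,s_a)$ be a basis of $H^0(M,L)$. Each $s_i$ extends to $\fX$. It is integral over the ring generated by the canonical sections, so it vanishes off $M$. Thus $s$ embeds $M$ in $\PP^a$, and its zero locus on $\fX$ is exactly $\fX\setminus M$.

\section{Quasimaps}

\subsection{Compactness}
A \emph{quasimap} is a morphism $u\colon C\to\fX$ from a nodal curve of genus zero which sends all generic points and nodes into $M$. It is given by a sheaf $\cE$ on $C\times\Sigma$, flat over $C$, with a trivialization of $\Lambda$ on $C$. Its degree $\beta$ is defined by $\deg u^*c_1(\fX)=2\beta$. When $C=\PP^1$, Grothendieck--Riemann--Roch gives
\[
2\beta=\int\big(2rc_2(\cE)-(r-1)c_1(\cE)^2\big),\qquad \deg u^*L=b\beta,
\]
for a constant integer $b>0$. So $\beta$ is an integer. Because $u^*s$ is nonzero, $\beta\ge0$, and $\beta=0$ only for constant maps to $M$.

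Given smooth points $x_1,\dots,x_n$ of $C$, not necessarily distinct, put $L'=u^*L(\sum x_i)$. Let $s'$ be the image of $u^*s$ in $H^0(L')^{a+1}$. It vanishes exactly at the $x_i$ and at the points which $u$ sends outside $M$.

\begin{lemma}\label{lm:proper}
(a) The quasimaps $\PP^1\to\fX$ of degree $\beta$ form a projective scheme $\overline{\cB}_\beta$.

(b) Consider the stack of nodal genus zero curves with a line bundle and $a+1$ sections whose common zeros are finitely many smooth points. For fixed $\beta$ and $n$, the morphism $(C,u,x_1,\dots,x_n)\mapsto(C,L',s')$ to this stack is representable and proper.
\end{lemma}

\begin{pf}
(a) The sheaves in question are the torsion-free sheaves on $\PP^1\times\Sigma$ which are stable on the generic fiber, with numerical invariants fixed by $v$, $\beta$ and $\deg\Lambda=0$. Since $r$ and $d$ are coprime, these are the stable sheaves for a polarization close to the fiber class, and there are no strictly semistable ones \cite[\S5.3]{HL10}. The trivialization of $\Lambda$ removes the scalar automorphisms.

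(b) A quasimap has no automorphisms over $C$, because $M$ is a scheme and $\cE$ is flat. Over a base of finite type the curves have boundedly many components, so the morphism is of finite type by (a).

For the valuative criterion let $(C,L',s')$ be defined over a discrete valuation ring and lifted over the generic point. The $x_i$ extend to sections. These lie in the zero locus of $s'$, and hence in the smooth locus. Dividing $s'$ by them, we may assume $n=0$. Since $M$ is closed in $\PP^a$, the map $u$ extends uniquely to the complement of finitely many smooth points of the special fiber. The surface $C$ is regular at these points. Let $j$ be the inclusion of the product of this complement with $\Sigma$.

Near the missing curves $\cE$ is torsion-free, and they have codimension two, so $j_*\cE$ is coherent. It has depth two along them. Hence a system of parameters of $C$ at a missing point is a regular sequence on $j_*\cE$, which is therefore flat over $C$. Conversely, any flat extension has depth two along these curves and so equals $j_*\cE$. The trivialization of $\Lambda$ and the isomorphism $u^*L\cong L'$ extend over the missing points by normality.
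\end{pf}

Each moduli space below is open in a stack of sections of a smooth Artin stack over a family of curves, the family being parametrized by a smooth Artin stack. The tangent complex of the target pulls back to a complex of vector bundles in degrees $-1$ and $0$. Its differential is generically injective on each component of the curve, so its hypercohomology lies in degrees $0$ and $1$. This gives a perfect obstruction theory \cite{Web22}, equivariant for the torus actions we use, to which virtual localization applies \cite{GP99,AKLPR}. For $\overline{\cB}_\beta$ the virtual tangent bundle is $1-\RHom_S(\cE,\cE)$, where $S=\PP^1\times\Sigma$, and the virtual dimension is $\dim M+2\beta$.

\subsection{Elementary Modifications}
Let $\cB_\beta\subset\overline{\cB}_\beta$ be the open set where $u(\infty)\in M$. Let $\CC^*$ act on $\PP^1$ fixing $0$ and $\infty$. Write $\mathsf T$ for the character $T_0\PP^1$, and put $z=c_1(\mathsf T)$. On the fixed locus of $\overline{\cB}_\beta$ the order of vanishing of $u^*s$ at $\infty$ is locally constant, so the fixed locus of $\cB_\beta$ is projective. For $\alpha\in\cH_v$ define
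\[
V_\beta(\alpha)=\ev_{\infty*}\frac{\ev_0^*\alpha\cap[\cB_\beta^{\CC^*}]^{\vir}}{\Eu(\mathcal N^{\vir})}\in H^*(M)[z^{\pm1}],\qquad V=\sum_\beta q^\beta V_\beta.
\]
Here $\Eu(\mathcal N^{\vir})$ is the Euler class of the virtual normal bundle, and $\ev_0^*\alpha$ is the equivariant class given by the sheaf $E_0=\cE|_{0\times\Sigma}$. The map $V_\beta$ lowers degree by $2\beta$, and $V_0=\kappa$. We extend $V$ linearly over $\CC[z,q]$.

\begin{proposition}\label{pr:hecke}
Let $w_1+w_2=v$ with $\langle w_1,w_2\rangle>0$, and let $\gamma_i\in\cH_{w_i}$. Then $V([\gamma_1,\gamma_2]_q)=zV(\rho)$ for some $\rho\in\cH_v[z,q]$.
\end{proposition}

\begin{pf}
Let $\Hk$ be the fiber product of $\ev_0\colon\cB_\beta\to\fC_v$ with $\fF_{w_1,w_2}$. It parametrizes quasimaps together with an exact sequence $0\to F_1\to E_0\to F_2\to0$, and it is projective over $\cB_\beta$. The Gysin pullback of $[\cB_\beta]^{\vir}$ is a virtual class on $\Hk$, with virtual tangent bundle
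\begin{equation}\label{eq:Tvir}
1-\RHom_S(\cE,\cE)+\RHom(F_1,F_2).
\end{equation}
Proper pushforward commutes with Gysin pullback. Hence $V_\beta(\gamma_1*\gamma_2)$ is the localized pushforward of $\gamma_1(F_1)\gamma_2(F_2)$ from $\Hk$ to $M$.

Let $i$ be the inclusion of $0\times\Sigma$, and put $\cE'=\ker(\cE\to i_*F_2)$. This sheaf is flat over the base of any family, its formation commutes with base change, and it is torsion-free on each copy of $S$. So it is flat over $\PP^1$ as well. From the chain $\cE'(-0)\subset\cE(-0)\subset\cE'\subset\cE$ we get an exact sequence
\[
0\to F_2\otimes\mathsf T^{-1}\to E_0'\to F_1\to0.
\]
We have $\Lambda(\cE')=\Lambda(\cE)(-k\cdot0)$ with $k=\chi(F_2\otimes W_1)$, so $\cE'(k\cdot0)$ is a quasimap. It agrees with $\cE$ at $\infty$. Performing the construction twice returns $\cE$. Thus it identifies $\Hk$ equivariantly with the space $\Hk'$ defined in the same way from $\fF_{w_2,w_1}$, for some degree $\beta'$.

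In equivariant $K$-theory,
\begin{align*}
\RHom_S(\cE,i_*F_2)&=\RHom(E_0,F_2),\\
\RHom_S(i_*F_2,\cE)&=-\mathsf T\,\RHom(F_2,E_0),\\
\RHom_S(i_*F_2,i_*F_2)&=(1-\mathsf T)\RHom(F_2,F_2).
\end{align*}
Since $\cE'=\cE-i_*F_2$, it follows that
\[
\RHom_S(\cE',\cE')=\RHom_S(\cE,\cE)-\RHom(F_1,F_2)+\mathsf T\,\RHom(F_2,F_1).
\]
Taking ranks gives $\beta'=\beta-\langle w_1,w_2\rangle$. The same identity shows that the virtual tangent bundle of $\Hk'$, which is $1-\RHom_S(\cE',\cE')+\mathsf T\,\RHom(F_2,F_1)$, equals (\ref{eq:Tvir}).

On a projective scheme the virtual class depends only on the $K$-theory class of the virtual tangent bundle \cite{Sie04}. So the two structures give the fixed locus the same virtual class, and its virtual normal bundle the same Euler class. Finally, the subsheaf and quotient on $\Hk'$ are $F_2\otimes\mathsf T^{k-1}$ and $F_1\otimes\mathsf T^k$. Twisting by these characters changes $\gamma_2$ and $\gamma_1$ by multiples of $z$, in a way that does not depend on $\beta$. Summing over $\beta$ gives the result.
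\end{pf}

\section{The Quantum Kirwan Map}

\subsection{Comparison with Stable Maps}
Let $\bt(\psi)$ be a polynomial in $\psi$ with values in $H^*(M)$, depending on formal parameters and vanishing when they do. Put
\begin{equation}\label{eq:cone}
\mathcal J(\bt)=z+\bt(-z)+\sum_{l,\beta}\frac{q^\beta}{l!}\ev_{0*}\left(\frac{\prod_{i=1}^l\ev_i^*\bt(\psi_i)}{z-\psi_0}\cap[\overline M_{0,l+1}(M,\beta)]^{\vir}\right).
\end{equation}
We use the following theorem of Givental \cite{Giv04}; see also \cite[\S2]{Iri23}. There are unique $\tau$ with values in $H^*(M)$ and $\mathbf u$ with values in $H^*(M)[z]$, equal to $0$ and $1$ when $\bt=0$, such that
\begin{equation}\label{eq:givental}
\mathcal J(\bt)=z\,\mathsf S(\tau)\mathbf u.
\end{equation}
Here $\mathsf S(\tau)=1+O(z^{-1})$ is the fundamental solution of the quantum differential equation. It is homogeneous and satisfies $z\partial_\phi\mathsf S=\mathsf S\circ(\phi\,\star_\tau)$ for $\phi\in H^*(M)$, where $\star_0=\star$.

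Let $t$ be the general element of a finite-dimensional graded subspace of $\cH_v$. Its coordinates are formal variables of the same parity as the corresponding basis elements. Put $I(t)=V(\exp(t/z))$.

\begin{proposition}\label{pr:cone}
Let $z+\bt(-z)$ be the part of $zI(t)$ with nonnegative powers of $z$. Then $zI(t)=\mathcal J(\bt)$.
\end{proposition}

\begin{pf}
We compare two moduli spaces which differ only in high codimension.

\emph{Step 1: The two spaces.} Fix $\beta,n,\delta\ge0$ and a large integer $m$, and put $k=\delta-b\beta-n$. Consider the following data:
\begin{itemize}
\item a nodal curve $C$ of genus zero, with a map of degree one to $\PP^1$ which is an isomorphism near $\infty$;
\item a quasimap $u$ of degree $\beta$, and smooth points $x_1,\dots,x_n$ of $C$;
\item a line bundle $K$ of degree $\delta$, and sections $\sigma_1\in H^0(K\otimes L'^{-1})$ and $\sigma_2\in H^0(K)^m$, such that $\sigma_1s'(\infty)\ne0$.
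\end{itemize}
Write $f=(\sigma_1s',\sigma_2)$. Let $\cG'$ be the stack of such data with $C=\PP^1$. Let $\cG$ be the stack of such data for which $f$ has no zeros, and for which every component contracted in $\PP^1$ satisfies $\deg K>0$ if it has one node, and $\deg K+\deg L'>0$ if it has two. The torus $\mathbb T=\CC^*\times\CC^*$ acts on both stacks. The first factor rotates $\PP^1$, and the second scales $\sigma_2$ with equivariant parameter $\lambda$.

Let $\cZ$ be the space of $(a+1+m)$-tuples of forms of degree $\delta$ on $\PP^1$, up to scale, whose first $a+1$ entries evaluated at $\infty$ define a point of $M$. It is a vector bundle over $M$, and $\cZ^{\mathbb T}$ is the zero section. The tuple $f$ defines a morphism $\cG'\to\cZ$. Givental's contraction \cite{Giv96}, which replaces each tree of $C$ by a common zero whose order is the $K$-degree of the tree, defines a morphism $\cG\to\cZ$.

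Both morphisms are proper. If $k<0$ then $\cG'$ is empty. Otherwise, replacing the condition at $\infty$ by $(\sigma_1,\sigma_2)\ne0$ compactifies $\cG'$ to a projective bundle over $\overline{\cB}_\beta\times(\PP^1)^n$. In this bundle $\cG'$ is the locus where the first $a+1$ entries of $f$ are not all zero at $\infty$.

For $\cG$, drop the conditions at $\infty$ and replace $(u,x_i)$ by $(L',s')$, which is a proper operation by Lemma \ref{lm:proper}. What remains is a quasimap, with a parametrized component, to the quotient of $\CC^{a+1}\times\CC\times\CC^m$ by $(\CC^*)^2$ with weights $(1,0),(-1,1),(0,1)$. Choose the character $(1,\nu)$ and a rational number $\epsilon>0$ with $\epsilon(b\beta+n)<1$ and $\epsilon\nu>2$. The length of a point for this character is the order of $s'$ plus $\nu$ times the order of $f$. Our conditions are therefore exactly $\epsilon$-stability, and these quasimaps form a proper Deligne--Mumford stack \cite[\S7.2]{CKM14}. Every tree has positive $K$-degree. So the conditions at $\infty$ again say just that the first $a+1$ entries of the contraction are not all zero there.

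\emph{Step 2: Their virtual classes agree.} Over the open set $\cZ^\circ$ of tuples without a common zero, $\cG$ and $\cG'$ are the same stack with the same obstruction theory. The complement of $\cZ^\circ$ has codimension at least $m$. Both virtual classes have dimension
\[
\dim M+2\beta+n+k+m(\delta+1)=\dim\cZ-a\delta-(b-2)\beta.
\]
Cap them with $\prod_i t(u(x_i))$ and push forward to $\cZ$. The resulting classes in $H^*_{\mathbb T}(\cZ)$ have degrees bounded independently of $m$, and they agree on $\cZ^\circ$. For large $m$ they are therefore equal. Restricting them to the zero section and dividing by its normal Euler class, we see that the localized pushforwards from $\cG$ and $\cG'$ to $M$ are equal.

Put $h=c_1(L)$, and let $y$ be a new variable. Multiply these pushforwards by $z(h+\lambda)^m\lambda^{m\delta}q^\beta y^k/n!$, sum over $\beta,n,\delta$, and expand in Laurent series at $z=0$. The two sums agree up to any prescribed order in $(\beta,n,\delta)$ once $m$ is large.

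\emph{Step 3: Localization on $\cG'$.} For $k\geq0$ the space $\cG'$ is a vector bundle over $\cB_\beta\times\CC^n\times\operatorname{Sym}^k\CC$, where the last factor records the zeros of $\sigma_1$. Its fiber is $H^0(K)^m$, and on the fixed locus $H^0(K)$ has Chern roots $h+\lambda+jz$ for $0\le j\le\delta$. The sum for $\cG'$ is thus
\begin{equation}\label{eq:F}
F=z\sum_{\beta,n,k\ge0}\frac{q^\beta y^k\,V_\beta(t^n)}{n!\,k!\,z^{n+k}}\prod_{j=1}^{\delta}\Big(1+\frac{h+jz}{\lambda}\Big)^{-m}.
\end{equation}
It involves only nonnegative powers of $\lambda^{-1}$ and $y$, and it becomes $zI(t)$ when both are set to zero.

\emph{Step 4: Localization on $\cG$.} At a fixed point the contraction lies in the zero section of $\cZ$. So the parametrized component is sent to a point of $M$, and the rest of $C$ lies over $0$. Let $C_1$ be the connected component of $\{\sigma_2=0\}$ containing the parametrized component. On $C_1$ the section $\sigma_1s'$ has no zeros. Hence $C_1$ contains no $x_i$, we have $K\cong u^*L$ there, and $u$ is an ordinary map to $M$.

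Call the connected components of the closure of $C\setminus C_1$ the \emph{legs}. Each leg meets $C_1$ in one node. Its component through that node is mapped by $f$ onto an orbit closure of the second $\CC^*$. So the class $\varpi$ of its tangent line at the node is a nonzero multiple of $\lambda$ plus a nilpotent class.

Legs are parametrized by fixed loci in the analogous moduli space of unparametrized curves with one marked point. These loci are proper, since they occur in $\cG^{\mathbb T}$ as the case of a single leg attached at $0$. Summing over them, with $\beta,n,\delta,k$ now denoting the invariants of the leg, define
\[
\bt'(\psi)=(h+\lambda)^m\sum\frac{\lambda^{m\delta}q^\beta y^k}{n!}\ev_*\frac{\prod_i t(u(x_i))\cap[\text{legs}]^{\vir}}{\Eu(\mathcal N^{\vir})(\varpi-\psi)},
\]
expanded in nonnegative powers of $\psi$. Every leg has $\delta\ge1$, so the sums below are finite in each order.

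The constant map contributes $z$, and a single leg attached at $0$ contributes $\bt'(-z)$. Every other fixed locus is obtained by gluing $l$ legs to $\overline M_{0,l+1}(M,\beta)$ and attaching the remaining marked point at $0$. Near $C_1$ the target is the total space of $L^{\oplus m}$ over $M$. So the normalization sequence splits the obstruction theory in the usual way \cite{GP99}. Its fixed part gives the product of the virtual classes, restricted to the diagonals of $M$. Its moving part consists of $H^0(C_1,u^*L)^m$, the moving parts of the legs less one fiber of $L^{\oplus m}$ for each, the smoothings of the nodes, and the motion of the point $0$.

Consequently $F$ is given by formula (\ref{eq:cone}) for $\bt'$, with the additional factor
\[
\frac{\lambda^{mb\beta}(\ev_0^*h+\lambda)^m}{c_\lambda(H^0(C_1,u^*L))^m}=1+O(\lambda^{-1})
\]
inside each integral. These integrals contain only negative powers of $z$, so $z+\bt'(-z)$ is the part of $F$ with nonnegative powers. By (\ref{eq:F}), $\bt'$ therefore involves only nonnegative powers of $\lambda^{-1}$ and $y$. Setting both to zero proves the proposition up to any prescribed order.
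\end{pf}

\begin{corollary}\label{cr:kirwan}
For $\alpha\in\cH_v$ the series $\mathsf S(0)^{-1}V(\alpha)$ has no negative powers of $z$. Its value $\kappa_q(\alpha)$ at $z=0$ defines a homomorphism of graded $\CC[q]$-algebras $\kappa_q\colon\cH_v[q]\to QH^*(M)$, which reduces to $\kappa$ at $q=0$.
\end{corollary}

\begin{pf}
For $\beta>0$ the class $zV_\beta(1)$ has degree $1-2\beta<0$, so it contains only negative powers of $z$. Thus $\bt=0$ when $t=0$. By (\ref{eq:givental}), $I(t)=\mathsf S(\tau)\mathbf u$, with $\tau=0$ and $\mathbf u=1$ at $t=0$. For any $\mathbf u'$ which is polynomial in $z$,
\[
z\partial_\alpha(\mathsf S(\tau)\mathbf u')=\mathsf S(\tau)\big(\partial_\alpha\tau\star_\tau\mathbf u'+z\partial_\alpha\mathbf u'\big).
\]
At $t=0$ we have $z\partial_\alpha I=V(\alpha)$ and $z\partial_\alpha z\partial_{\alpha'}I=V(\alpha\alpha')$. The first equation gives polynomiality and $\kappa_q(\alpha)=\partial_\alpha\tau|_{t=0}$. The second gives $\kappa_q(\alpha\alpha')=\kappa_q(\alpha)\star\kappa_q(\alpha')$. Homogeneity follows from that of $V$ and $\mathsf S$, and the last claim from $V_0=\kappa$.
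\end{pf}

\subsection{The Kernel}

\begin{theorem}\label{th:kernel}
The map $\kappa_q\colon\cH_v[q]\to QH^*(M)$ is onto. Its kernel is generated by $\upsilon$ and the $q$-commutators $[\gamma_1,\gamma_2]_q$, where $\gamma_i\in\cH_{w_i}$, $w_1+w_2=v$ and $\langle w_1,w_2\rangle>0$.
\end{theorem}

\begin{pf}
The map is onto modulo $q$, so it is onto by induction on degree. Let $\mathcal I$ be the ideal in the statement. We have $V(\upsilon)=0$, and Proposition \ref{pr:hecke} and Corollary \ref{cr:kirwan} show that $\kappa_q$ kills the commutators. So $\mathcal I\subset\ker\kappa_q$. Modulo $q$ the commutators become the products of Lemma \ref{lm:classical}, so $\mathcal I$ maps onto $\ker\kappa$.

A homogeneous element of $\ker\kappa_q$ therefore differs from an element of $\mathcal I$ by some $q\alpha$. Since $QH^*(M)$ is free over $\CC[q]$, the class $\alpha$ lies in $\ker\kappa_q$. It has lower degree, and we conclude by induction.
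\end{pf}

The pairing comes for free. The images of the classes $\alpha\in\cH_v$ with $\deg\alpha\le\dim M$ span $QH^*(M)$ over $\CC[q]$. For these, $\int_M\kappa_q(\alpha)=\int_M\kappa(\alpha)$ by degree. So Theorem \ref{th:kernel} and Witten's formulas \cite{Wit92,JK98} determine $QH^*(M)$ as a Frobenius algebra.

\section{The Quantum Mumford Relations}

\subsection{The Relations}
Let $J$ be the Jacobian of $\Sigma$ and $\theta$ its theta class. Identify $J$ with the variety of line bundles of degree $e$ by twisting with $\cO(ep)$. Let $\cL_e$ be the Poincar\'e bundle of degree $e$ which is trivial on $J\times p$. Then $c_1(\cL_e)=\eta+e\,\pt$, where $\eta^2=-2\theta\,\pt$. Define
\begin{align*}
\bY(x)&=c_x(E^\vee)\in(\cH_v\otimes H^*(\Sigma))(\!(x^{-1})\!),\\
Q_e(x)&=c_x(-\RHom(E,\cL_e))\in(\cH_v\otimes H^*(J))(\!(x^{-1})\!),
\end{align*}
where $E^\vee$ is the derived dual. Our two families of relations are as follows.

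\medskip
\noindent(R1) The coefficients of the negative powers of $x$ vanish in
\[
\bY\big(x+(2g-2)\pt\big)+(-q)^r\,\bY(x)^{-1}.
\]

\noindent(R2) For every integer $e$, with $n=d-re$, and every homogeneous $\ell\in H^*(J)[x]$ with $\deg\ell\le n-(r-1)(g-1)$,
\[
\int_J\Res\,\ell\cdot\Big(Q_e(x)+q^n(-x)^{r(g-1)-n}\exp(-r\theta/x)\Big)=0.
\]

The relations (R1) express the Chern classes $c_k(E)$ with $k>r$ in terms of the lower ones, whose K\"unneth components are the generators of Atiyah and Bott. At $q=0$ the relations (R2) are among Mumford's.

To recognize these as commutators, note that $\fC_{(0,1)}=\Sigma\times B\Gm$, so that $\cH_{(0,1)}=H^*(\Sigma)[x]$. Also, the determinant maps $\fC_{(1,e)}$ to $J\times B\Gm$, and it is an isomorphism on the open substack of line bundles. We use it to regard $H^*(J)[x]$ as a subring of $\cH_{(1,e)}$, with $x=c_1(\det F|_p)$ for the universal sheaf $F$.

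\begin{lemma}\label{lm:products}
The following formulas hold in $\cH_{(r,d)}$, whether or not $r$ and $d$ are coprime.

(a) If $r\ge1$ and $\xi\in\cH_{(0,1)}$, then
\[
1*\xi=\int_\Sigma\Res\,\xi\,\bY(x)^{-1},\qquad
\xi*1=-(-1)^r\int_\Sigma\Res\,\xi\,\bY\big(x+(2g-2)\pt\big).
\]

(b) If $r\ge2$ and $\ell\in H^*(J)[x]\subset\cH_{(1,e)}$, then $1*\ell=\int_J\Res\ell\,Q_e$. If moreover $\deg\ell\le n-(r-1)(g-1)$, then
\[
\ell*1=-\int_J\Res\,\ell\cdot(-x)^{r(g-1)-n}\exp(-r\theta/x).
\]
\end{lemma}

\begin{pf}
Let $U=[U^0\to U^1]$ be a complex of vector bundles on a smooth stack. The space $\PP(U)$ of lines in $H^0(U)$ is the zero locus of a section of $U^1\otimes\cO(1)$ on $\PP(U^0)$. If it has the expected dimension, then a polynomial $f$ in $c_1(\cO(1))$ pushes forward to $\Res f(x)c_x(-U)$. The complexes below have such presentations on every open substack of finite type, which is enough.

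(a) Write $\Delta\subset\Sigma\times\Sigma$ for the diagonal. A nonzero map to a sheaf of length one is onto, and a nonzero map from such a sheaf is injective. So the two stacks $\fF$ are $\PP(U)$ over $\fC_{(r,d)}\times\Sigma$, with $U=\RHom(E,\cO_\Delta)=E^\vee$ and $U=\RHom(\cO_\Delta,E)=E\otimes T_\Sigma[-1]$ respectively. Both have the expected dimension. The generator $x$ of $\cH_{(0,1)}$ is $c_1(\cO(1))$ in the first case and $-c_1(\cO(1))$ in the second. This gives the formulas.

(b) Let $\mathfrak P=\PP(\RHom(E,\cL_e))$ be the stack of nonzero maps from $E$ to a line bundle of degree $e$. On the locus where the cokernel has length $k$, such a map consists of a line bundle quotient of degree $e-k$ and a divisor of degree $k$. This locus has dimension $(r-1)k$ less than the expected dimension of $\mathfrak P$. So $\mathfrak P$ has the expected dimension, and the locus $k=0$ is dense in it.

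On $\fC_{(1,e)}\times\Sigma$ the sheaf $F$ is a line bundle outside codimension two. So there is a natural map $F\to F^{\vee\vee}=\det F$, which is nonzero on every fiber. Composing with it sends a rank one quotient $E\to F$ to a point of $\mathfrak P$. This defines a proper morphism $\fF\to\mathfrak P$, which is an isomorphism over $k=0$ and pulls $c_1(\cO(1))$ back to $x$. The formula for $1*\ell$ follows.

The class $\ell*1$ has degree $\deg\ell-n+(r-1)(g-1)\le0$. So it can be computed over the substack of vector bundles, where $\fF=\PP(\RHom(\cL_e,E))$ and $x=-c_1(\cO(1))$. Classes of positive degree in $\cH_{(r,d)}$ do not contribute. Without them, $\RHom(\cL_e,E)$ has Chern character $n-r(g-1)-r\theta$, which gives the stated formula.
\end{pf}

\subsection{Completeness}

\begin{theorem}\label{th:mumford}
The relations \textup{(R1)} and \textup{(R2)} lie in the kernel of $\kappa_q$. Together with $\upsilon$ they generate the kernel once $q$ is inverted.
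\end{theorem}

\begin{pf}
By Lemma \ref{lm:products}, (R1) says that $[\xi,1]_q=0$ and (R2) says that $[1,\ell]_q=0$. So they hold by Theorem \ref{th:kernel}.

For the converse, homogeneity lets us set $q=1$. The bracket is then the ordinary supercommutator of the Hall algebra, defined for classes in either order. Let $\phi$ be the quotient map of $\cH_v$ by the ideal generated by (R1) and (R2). We must show that $\phi$ kills every commutator. We will use the identity
\begin{equation}\label{eq:cyclic}
[\gamma_1*\gamma_2,\gamma_3]=[\gamma_1,\gamma_2*\gamma_3]\pm[\gamma_2,\gamma_3*\gamma_1],
\end{equation}
together with the following observation.

\medskip
\noindent$(\dagger)$ Let $\gamma_1\in\cH_w$ and $\gamma_2\in\cH_{v-w}$, where $v-w$ has positive rank. Substitute $\ch(F_2)=\ch(E)-\ch(F_1)$ in $\gamma_2$. This writes $[\gamma_1,\gamma_2]$ as an $\cH_v$-linear combination of commutators $[\gamma,1]$ with $\deg\gamma\le\deg\gamma_1+\deg\gamma_2$. The terms of top degree are found by replacing $\ch(E)$ with $r+d\,\pt$.

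\medskip
\emph{Step 1: Reduction to rank one.} For $k\geq 2$ we have $\cH_{(0,k)}=\cH_{(0,1)}*\cH_{(0,k-1)}$. Indeed $\pi$ is generically finite, so $1*1$ is a nonzero constant, and the projection formula applies. Similarly, if $w$ has rank at least two and $e\ll0$, Lemma \ref{lm:products}(b) gives a power of $x$ whose product with $1$ is a nonzero constant. So $\cH_w=\cH_{(1,e)}*\cH_{w-(1,e)}$.

The Hall algebra is thus generated by $\cH_{(0,1)}$ and the $\cH_{(1,e)}$. By (\ref{eq:cyclic}) it is enough to treat commutators with these generators. By $(\dagger)$ and (R1), $\phi$ kills all commutators with $\cH_{(0,1)}$. By $(\dagger)$ again, it remains to show that
\[
B_e(\gamma)=\phi[\gamma,1]
\]
vanishes for all $e$ and all $\gamma\in\cH_{(1,e)}$. Define the \emph{excess} of $\gamma$ to be
\[
\deg(\gamma*1)=\deg\gamma-n+(r-1)(g-1),\qquad n=d-re.
\]
For $\xi\in\cH_{(0,1)}$ and $\gamma\in\cH_{(1,e-1)}$, identity (\ref{eq:cyclic}) gives
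\begin{equation}\label{eq:two}
B_e(\xi*\gamma)=\pm\phi[\gamma,1*\xi],\qquad B_e(\gamma*\xi)=\phi[\gamma,\xi*1].
\end{equation}

\emph{Step 2: Nonpositive excess.} Lemma \ref{lm:classical} and Step 1 show that $\mathcal T=\cH_{(0,1)}*\cH_{(1,e-1)}$ is the kernel of restriction to line bundles. So $\cH_{(1,e)}=H^*(J)[x]\oplus\mathcal T$. We have $\deg(\xi*\gamma)=\deg\xi+\deg\gamma+1$ and $\deg(1*\xi)=\deg\xi-(r-1)$. Hence $(\dagger)$ and the first identity in (\ref{eq:two}) express the value of $B_e$ on an element of $\mathcal T$ through values of $B_{e-1}$. The new arguments have degree smaller by at least $r$, and excess smaller by at least $2r$.

By (R2), $B_e$ vanishes on the elements of $H^*(J)[x]$ of excess at most zero. Induction on the degree now shows that every $B_e$ vanishes on all classes of excess at most zero.

\emph{Step 3: Positive excess.} Let $\nu>0$, and suppose every $B_e$ vanishes in excess less than $\nu$. By the argument of Step 2, in excess $\nu$ the value $B_e(\gamma)$ depends only on the restriction of $\gamma$ to line bundles. Apply the second identity in (\ref{eq:two}) to $\ell\in H^*(J)[x]\subset\cH_{(1,e-1)}$ and $\xi\in H^*(\Sigma)$, with $\ell*\xi$ of excess $\nu$.

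On line bundles $F$ we have $\ell*\xi=\int_\Sigma\ell(F(-\Delta))\,\xi$. On the right-hand side only the top terms in $(\dagger)$ survive. So we compute $\xi*1$ by Lemma \ref{lm:products}(a) in rank $r-1$, using the Chern series
\[
\frac{y^r-d\,\pt\,y^{r-1}}{y-c},\qquad c=x+\eta+(e-1)\pt,
\]
in a new variable $y$. The result is
\begin{equation}\label{eq:recursion}
B_e\Big(\int_\Sigma\ell(F(-\Delta))\,\xi\Big)=(-1)^rB_{e-1}\Big(\ell\int_\Sigma\xi\,(c^r-d\,\pt\,c^{r-1})\Big).
\end{equation}
Taking $\xi=\pt$ gives
\begin{equation}\label{eq:shift}
B_e(\ell)=(-1)^rB_{e-1}(x^r\ell).
\end{equation}
So it is enough to treat $e\ll0$.

Next take $\xi\in H^1(\Sigma)$. The operator $\ell\mapsto\int_\Sigma\ell(F(-\Delta))\xi$ is $\CC[x]$-linear and lowers the cohomological degree on $J$ by one; call it $\iota_\xi$. The classes $\xi^\#=\int_\Sigma\xi\eta$ span $H^1(J)$. Applying (\ref{eq:recursion}) to $x\ell$ and using (\ref{eq:shift}) gives
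\[
B_e(\xi^\#\ell)=\pm r^{-1}B_e(x\,\iota_\xi\ell),
\]
where the sign depends only on the parity of $\ell$. This lowers the cohomological degree on $J$ by two. So in excess $\nu$ the functional $B_e$ vanishes on odd classes, and it is determined by $B_e(x^k)$, where $k=\nu+n-(r-1)(g-1)$. We may assume $k$ is a positive integer. The same rule shows that $B_e(\theta x^{k-1})=c_0B_e(x^k)$ for a constant $c_0$ which does not depend on $e$, $k$ or $B$.

To find $c_0$, consider the $\CC$-valued functionals $\gamma\mapsto\gamma*1$ on classes of excess zero. They vanish on $\mathcal T$, and they satisfy (\ref{eq:recursion}) by associativity. Their values are given by Lemma \ref{lm:products}(b), from which $c_0=-g/r$.

Finally take $\xi=1$ and $\ell=x^{k+1}$. Replacing $F$ by $F(-\Delta)$ replaces $x$ by $x-\pt$. So (\ref{eq:recursion}) and (\ref{eq:shift}) give
\[
-(k+1)B_e(x^k)=-(n+r)B_e(x^k)-r(r-1)B_e(\theta x^{k-1}).
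\]
With $c_0=-g/r$ this reads $\nu B_e(x^k)=0$. Hence every $B_e$ vanishes in excess $\nu$, and induction on $\nu\in\frac12\mathbb Z$ finishes the proof.
\end{pf}

\section{The Spectrum}

From now on $q=1$. The eigenvalues of quantum multiplication by a class are its values under the algebra homomorphisms $QH^*(N)\to\CC$. Put $\varepsilon=(-1)^{r(g-1)+d}$.

\begin{theorem}\label{th:spectrum}
The algebra homomorphisms $QH^*(N)\to\CC$ correspond bijectively to the pairs of complex polynomials
\begin{align*}
P&=x^r+p_2x^{r-2}+\dots+p_r,\\
A&=x^{r(g-1)+d}+a_1x^{r(g-1)+d-1}+\cdots
\end{align*}
such that, with $D=P^2-4(-1)^r$, the polynomial
\begin{equation}\label{eq:pell}
D\,(A^2-4\varepsilon D^{g-1})
\end{equation}
is a square. The homomorphism corresponding to $(P,A)$ sends $c_1(N)$ to $2ra_1$.
\end{theorem}

\begin{pf}
Homomorphisms to $\CC$ kill odd classes. By (\ref{eq:MN}) and Theorem \ref{th:mumford}, we must therefore find the homomorphisms $\phi\colon\cH_v\to\CC$ which kill $\upsilon$, (R1) and (R2). We ignore $\upsilon$ until the end.

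\emph{Step 1: The relations in terms of two series.} Write $\phi(\bY)=Y(1-\rho\,\pt)$. Define $Q$, with leading coefficient one, by $Q'/Q=\rho+(g-1)h$, where $h=Y'/Y$. Since $\cH_v$ is free, giving $\phi$ is the same as giving arbitrary series
\[
Y=x^r(1+O(x^{-1})),\qquad Q=x^{r(g-1)+d}(1+O(x^{-1})).
\]
By Grothendieck--Riemann--Roch, a formal Chern root $\alpha+\delta\,\pt$ of $E$ contributes $(x-\alpha)^{\delta+g-1-e}\exp(\theta/(x-\alpha))$ to $Q_e$. Hence
\[
\phi(Q_e)=QY^{-e}\exp(\theta h).
\]

Put $\bar Y=(-1)^r/Y$. The $H^0(\Sigma)$ component of (R1) says that $P=Y+\bar Y$ is a polynomial. Assume this. Then $\sqrt D=Y-\bar Y$ and $h=P'/\sqrt D$. Since $D$ is not a square, $\CC(x,\sqrt D)$ is a quadratic extension of $\CC(x)$ inside $\CC(\!(x^{-1})\!)$. We denote its conjugation by a bar.

The $H^2(\Sigma)$ component of (R1) says that $(2g-2)Y'-\rho\sqrt D$ is a polynomial. Using $2Y=P+\sqrt D$, this is equivalent to
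\begin{equation}\label{eq:ode}
\frac{Q'}{Q}=\frac{g-1}{2}\,\frac{D'}{D}+\frac{\Pi}{\sqrt D}\qquad\text{for some polynomial }\Pi.
\end{equation}
Comparing coefficients of $\theta^i$, we see that (R2) says the following. For all integers $m=-e$ and all $0\le i\le g$,
\begin{equation}\label{eq:R2}
QY^mh^i+(-x)^{r(g-1)-d-rm}(-r/x)^i\big(1+O(x^{-1})\big)\ \text{ is a polynomial}
\end{equation}
for some choice of the series $O(x^{-1})$.

\emph{Step 2: The relations imply the Pell equation.} Take $i=0$ and $m$ large in (\ref{eq:R2}), and write the polynomial as $A_m=QY^m+\epsilon_m$. The sequence $QY^m$ satisfies the recursion
\[
f_{m+1}-Pf_m+(-1)^rf_{m-1}=0.
\]
So the left-hand side has the same value for $f=A$ as for $f=\epsilon$. This value is a polynomial, and it is $O(x^{-1})$ for large $m$, so it is zero.

The solutions of the recursion are the combinations of $Y^m$ and $\bar Y^m$. Since $\epsilon_m$ tends to zero, $\epsilon_m=Q^*\bar Y^m$ for a series $Q^*$ with leading term $(-x)^{r(g-1)-d}$. Running the recursion backward shows that $QY^m+Q^*\bar Y^m$ is a polynomial for every $m$. Solving for $Q$ and $Q^*$ from two consecutive values of $m$, we find that $Q\in\CC(x,\sqrt D)$ and $Q^*=\bar Q$.

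Adding (\ref{eq:ode}) to its conjugate and comparing leading terms gives
\[
Q\bar Q=\varepsilon D^{g-1}.
\]
The polynomial $A=Q+\bar Q$ is monic of degree $r(g-1)+d$. The polynomial (\ref{eq:pell}) is the square of the rational function $(Q-\bar Q)\sqrt D$, which must then be a polynomial itself.

\emph{Step 3: The Pell equation implies the relations.} Suppose (\ref{eq:pell}) equals $C^2$, with $C$ monic. Put
\[
Y=\tfrac12(P+\sqrt D),\qquad Q=\tfrac12(A+C/\sqrt D).
\]
These series have the required leading terms, and this construction is inverse to that of Step 2. We have $Q+\bar Q=A$ and $Q\bar Q=\varepsilon D^{g-1}$. So $Q$ is integral over $\CC[x]$, and at finite points it vanishes only over zeros of $D$.

Equation (\ref{eq:ode}) holds with the rational function $\Pi=\frac12\sqrt D\,(Q'/Q-\bar Q'/\bar Q)$, whose only possible poles are zeros $x_0$ of $D$. There $\Pi=O(|x-x_0|^{-1/2})$, so $\Pi$ is a polynomial.

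For (\ref{eq:R2}) it suffices to show that the rational function
\[
QY^mh^i+\bar Q\bar Y^m(-h)^i
\]
is a polynomial, because its second term has the required leading coefficient. Since $Y$ is a unit, again the only possible poles are zeros $x_0$ of $D$. At a zero of order $\mu\ge2$ the function $h=P'/\sqrt D$ has order $\mu/2-1\ge0$, so there is no pole. A simple zero is a branch point. There $Q$ and $\bar Q$ both have order $(g-1)/2$, and $h$ has order $-1/2$. As $i\le g$, the function is $O(|x-x_0|^{-1/2})$, and again it has no pole.

\emph{Step 4: Normalization.} Tensoring $E$ with the universal line bundle of $B\Gm$ gives an action of $\CC$ on the set of all $\phi$, by translation of $x$. This action preserves the Pell equation. It adds $c$ to $\phi(\upsilon)$ when it adds $rc$ to $\phi(c_1(E|_p))$. So we may replace the condition $\phi(\upsilon)=0$ by the condition that $P$ has no $x^{r-1}$ term.

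The class $\int_\Sigma(c_1(E)^2-2r\ch_2(E))$ is invariant under this action. It has degree $1<\deg q$, so $\kappa_q$ sends it to $c_1(M)$. In our normalization $\phi$ sends it to $-2r\phi(\int_\Sigma\ch_2E)$, while $\rho=d/x+\phi(\int_\Sigma\ch_2E)/x^2+\cdots$. Its value is therefore $2r$ times the second coefficient of $Q$. That coefficient is $a_1$, since $\bar Q/Q=O(x^{-2d})$.
\end{pf}

The simplest solutions occur when $P$ is a Chebyshev polynomial, at the points of the Seiberg--Witten family studied by Douglas and Shenker \cite{DS95}.

\begin{corollary}\label{cr:chebyshev}
Let $k_1,\dots,k_{r-1}$ be integers with $|k_j|\le g-1$, and put $\zeta=\exp(\pi i/r)$. Let $\sigma$ satisfy $\sigma^{2r}=1$ and $\sigma^{2d}=\zeta^{2\sum_j j(g-1-k_j)}$. Then
\[
4r\sigma\sum_{j=1}^{r-1}k_j\sin(\pi j/r)
\]
is an eigenvalue of quantum multiplication by $c_1(N)$. In particular $4r(g-1)\cot(\pi/2r)$ is an eigenvalue.
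\end{corollary}

\begin{pf}
Put $x=\omega-\sigma^2/\omega$ and $Y=\omega^r$, so that conjugation is $\omega\mapsto-\sigma^2/\omega$. Then $P=Y+\bar Y$ is a monic polynomial in $x$ with no $x^{r-1}$ term. The function $\sqrt D=Y-\bar Y$ vanishes at the points $\omega=i\sigma\zeta^j$. Hence
\[
Q=\omega^d\,(\sqrt D)^{g-1}\prod_{j=1}^{r-1}\left(\frac{\omega-i\sigma\zeta^j}{\omega-i\sigma\zeta^{-j}}\right)^{k_j}
\]
is a Laurent polynomial in $\omega$, and $A=Q+\bar Q$ is a polynomial in $x$. Each fraction in the product has norm $\zeta^{2j}$, so
\[
Q\bar Q=(-1)^{d+g-1}\sigma^{2d}\zeta^{2\sum jk_j}D^{g-1}=\varepsilon D^{g-1}.
\]
Thus $(P,A)$ is a solution. Expanding at infinity gives $a_1=2\sigma\sum k_j\sin(\pi j/r)$. For the last statement take every $k_j=g-1$ and $\sigma=1$.
\end{pf}

For $r=2$ the corollary gives the eigenvalues $\pm8k$ for $k\equiv g-1$ and $\pm8ik$ for $k\equiv g$ modulo two, where $0\le k\le g-1$. This agrees with \cite{Mun99}.

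In higher rank the Chebyshev solutions are not the whole spectrum. For $r=3$, $g=2$ and $d=1$ take
\[
P=x^3+\frac{x}{3}+\frac{56i}{27},\qquad A=\Big(x-\frac{2i}{3}\Big)(P+2i).
\]
Then $D=(x+i/3)^2A$ and
\[
A-4\Big(x+\frac i3\Big)^2=\Big(x^2-\frac{i}{3}x-\frac{16}{9}\Big)^2,
\]
so (\ref{eq:pell}) is a square. Here the curve $y^2=D$ has geometric genus one, and the eigenvalue of $c_1(N)$ is $-4i$. It does not occur in Corollary \ref{cr:chebyshev}, whose eigenvalues for $r=3$ have absolute values in $6\sqrt3\,\mathbb Z$.

\end{document}
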